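\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\Sz}{\mathit{Sz}}
\newcommand{\rSz}{\widetilde{\mathit{Sz}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\co}{\colon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title[Szab\'o homology and the branched double cover]
{Szab\'o homology and the spectral sequence of a branched double cover}
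\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two spectral sequences start at the mod $2$ Khovanov homology of a link.
One converges to the Heegaard Floer homology of the branched double cover,
and was computed by Lipshitz, Ozsv\'ath and Thurston. The other, due to
Szab\'o, is given by closed formulas. They were conjectured to agree. We show
that their last pages can have different ranks: the torus knot $T(7,71)$ is a
counterexample, and the rank of Szab\'o homology is not bounded by any
polynomial in the rank of Heegaard Floer homology. The obstruction is the
quantum grading, so the argument also disproves Baldwin's conjecture that the
first spectral sequence is bigraded. Along the way we compute the stable
Khovanov homology of torus knots modulo $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\Sigma(L)$ for the double cover of $S^3$ branched along a link $L$, and
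take all homology with coefficients in $\F=\F_2$. The Khovanov homology of $L$
and the Heegaard Floer homology of $\Sigma(L)$ are related as follows.

\begin{theorem}[Ozsv\'ath--Szab\'o \cite{OS},
Lipshitz--Ozsv\'ath--Thurston \cite{LOT1,LOT2}]\label{thm:LOT}
There is a spectral sequence from the reduced Khovanov homology of $L$ to
$\HFa(-\Sigma(L))$, and it can be computed combinatorially from a plat
presentation of $L$.
\end{theorem}

The computation in \cite{LOT1} is an algorithm, which tensors together one
filtered bimodule for each crossing. One would like a formula instead, and
there has long been a candidate. Szab\'o \cite{Szabo} defined higher
differentials directly on Khovanov's cube, in terms of planar configurations of
circles and arcs. We write $\Sz(L)$ for the last page of the resulting spectral
sequence, and $\rSz(L)$ for its reduced version. The problem of comparing the
two constructions is raised in \cite[Section 1.2]{LOT1}. Seed
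\cite[Conjectures 1.1 and 1.2]{Seed} conjectured that for knots they agree page
by page, and in particular that
\begin{equation}\label{eq:conj}
 \dim\rSz(K)=\dim\HFa(\Sigma(K)).
\end{equation}
Computations of Seed and Zhan confirm Equation~\eqref{eq:conj} for all knots
with at most $14$ crossings, apart from eleven for which the right side was not
computed. In Szab\'o's spectral sequence, $d_r$ raises the quantum grading by
$2r-2$. Baldwin \cite[Conjecture 1.1]{Baldwin} conjectured that the same is
true in Theorem~\ref{thm:LOT}.

We show that all of these conjectures are false.

\begin{theorem}\label{thm:main}
Let $g,k\geq1$, let $d=\lceil g/2\rceil$, and let $K$ be the torus knot
$T(2g+1,(4g+2)k+1)$. Then
\[
 \dim\rSz(K)\geq\binom{k+d}{d},
 \qquad\text{whereas}\qquad
 \dim\HFa(\Sigma(K))=(4g-2)k+1.
\]
Hence no polynomial in $\dim\HFa(\Sigma(K))$ bounds $\dim\rSz(K)$ for all knots.
Moreover, Equation~\eqref{eq:conj} fails for $T(7,14k+1)$ for every $k\geq5$.
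For $T(7,71)$, its left side is at least $63$ and its right side is $51$.
\end{theorem}

The failure cannot be repaired by choosing different formulas with the same
grading behavior. By a \emph{bigraded Khovanov--Floer theory} we mean a
spectral sequence starting at unreduced Khovanov homology, compatible with
cobordisms and disjoint unions, in which $d_r$ has bidegree $(r,2r-2)$; see
Definition~\ref{def:KF}. We call such a theory \emph{normalized} if
$\dim E_\infty$ equals $6$, $2$ and $6$ on the knots $T(2,3)$, $T(3,5)$ and
$T(3,7)$, respectively. These are the values of $2\dim\HFa(\Sigma(K))$.

\begin{theorem}\label{thm:general}
In any normalized bigraded Khovanov--Floer theory,
\begin{align}
 \dim E_\infty\bigl(T(2g+1,(4g+2)k+1)\bigr)
   &\geq2\binom{k+d}{d}, && d=\lceil g/2\rceil,\label{eq:bound1}\\
 \dim E_\infty\bigl(T(7,14k+1)\bigr)
   &\geq8k^2-20k+25, && k\geq3.\label{eq:bound2}
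\end{align}
Consequently, no bigraded Khovanov--Floer theory satisfies
$\dim E_\infty(K)=2\dim\HFa(\Sigma(K))$ for all knots $K$.
\end{theorem}

\begin{corollary}\label{cor:Baldwin}
There is a link for which the spectral sequence of Theorem~\ref{thm:LOT} does
not inherit a quantum grading raised by $2r-2$ under $d_r$. It can be taken to
be the split union of an unknot and a torus link on at most seven strands.
\end{corollary}

\begin{corollary}\label{cor:cover}
The dimension of $\Sz(K)$ is not determined by $\Sigma(K)$.
\end{corollary}

\subsection{Description of the argument}

Fix the number $N$ of strands, and let the number of twists go to infinity. The
Khovanov homology of the left-handed torus links then converges to a
commutative algebra $A_N$, and a Khovanov--Floer theory gives a spectral
sequence of algebras starting at $A_N$. Our first task is to compute this
algebra. The bidegrees below are explained in Section~\ref{sec:conventions}.

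\begin{theorem}\label{thm:algebra}
The algebra $A_N$ is generated by classes $x_k$ of bidegree $(2k,2)$, for
$0\leq k\leq N-1$, and classes $\xi_k$ of bidegree $(2k+1,3)$, for $k$ odd and
$1\leq k\leq N-1$. It is a free module over
\[
 \F[x_0,\dots,x_{N-1}]\big/\bigl(x_k^2\ :\ 2k\leq N-1\bigr),
\]
with basis the square-free monomials in the $\xi_k$. The classes $x_k$ and
$\xi_k$ come from $A_{k+1}$.
\end{theorem}

Next we show that $d_2x_{2i}=x_{2i-1}$ for all $i$. For $i=1$ this is forced by
the normalization. It propagates to larger $i$ because $d_2$ must preserve the
subspace of $A_N$ coming from a single full twist. For $N=2g+1$, the $E_3$ page
is then an exterior algebra over a polynomial ring in $\lceil g/2\rceil$
variables. Finally, the Leibniz rule and the $\delta$-grading modulo $4$ show
that no later differential can hit this polynomial ring. So the last page grows
polynomially in the number of twists, while the Heegaard Floer homology grows
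only linearly.

We use two small computations from \cite{Seed}: that
$\dim\Kh(T(3,7))=18$, and that Szab\'o's theory is normalized. The second is
not needed for Theorem~\ref{thm:general} or Corollary~\ref{cor:Baldwin}.

\subsection{Further remarks}

On the level of bigraded groups, Theorem~\ref{thm:algebra} is the mod $2$ case
of a conjecture of Gorsky, Oblomkov and Rasmussen \cite{GOR}. For small $N$,
see \cite{Benheddi,Kelomaki}. Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW}
proved a weak form of the conjecture for all $N$, in which the predicted answer
appears as a page of a spectral sequence converging to stable homology. The
idea of using the link-splitting deformation of Batson and Seed \cite{BS} to
find relations in stable homology is theirs. The classes $x_k$ and the
filtration in Section~\ref{sec:strand} are due to Hogancamp \cite{Hogancamp}.
The technique of pulling turnbacks through twists goes back to Sto\v si\'c
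\cite{Stosic} and Rozansky \cite{Rozansky}, and classes like the one in
Proposition~\ref{prop:binomial} appear in work of Ren \cite{Ren}. We include
proofs because we need precise information modulo $2$ at a finite stage of
twisting.

The functoriality on which our argument rests was established by Baldwin,
Hedden and Lobb \cite{BHL}. Baldwin \cite{Baldwin} used naturally defined
cycles to compute the spectral sequence of Theorem~\ref{thm:LOT} for $T(3,4)$
and $T(3,5)$. In another direction, Qiu and Ye \cite{QY} have recently lifted
the monopole version of that spectral sequence to the integers.

Several questions remain. We do not locate the differential that violates the
grading in Corollary~\ref{cor:Baldwin}, and we do not claim that $T(7,71)$ is
the smallest counterexample. We also do not know whether the left side of
Equation~\eqref{eq:conj} is always at least the right side. Our examples were
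suggested by the thought that Szab\'o's complex might count only holomorphic
curves that avoid the anti-diagonal in the symmetric product; compare
\cite{SS,Tweedy}. That thought plays no role in the proofs.

\subsection{Organization}

Section~\ref{sec:background} fixes conventions and recalls the stable limit.
Section~\ref{sec:skein} analyzes two families of skein sequences, which are
used in Section~\ref{sec:algebra} to prove Theorem~\ref{thm:algebra}. The
differentials are studied in Section~\ref{sec:differentials}. In
Section~\ref{sec:together} we deduce the remaining results, and work out the
case of seven strands.

\section{Twists and their products}\label{sec:background}

\subsection{Conventions}\label{sec:conventions}

We work over $\F$ in Bar-Natan's category of dotted cobordisms \cite{BN}, in
which a component with two dots vanishes. A \emph{complex on $N$ strands} is a
bounded-below complex of crossingless $(N,N)$-tangles. Such complexes are
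multiplied by stacking, with unit $\one$. A complex on fewer strands is
regarded as one on $N$ strands by adding vertical strands on the right.

Differentials lower the homological grading $h$ by one. They preserve the
quantum grading $q$, in which a saddle has degree $1$ and a dot has degree $2$.
It is convenient to replace $q$ by $v=q-h$. \emph{All bidegrees from now on are
pairs $(h,v)$}, except in Definition~\ref{def:KF}. Thus differentials and
connecting maps have bidegree $(-1,1)$. We write $C\sh{a,b}$ for $C$ with its
bidegrees raised by $(a,b)$, and $W^j$ for the part of a bigraded group $W$
with $v=j$.

Let $e_i$ be the cup-cap tangle on strands $i$ and $i+1$. We let $\sigma_i$
denote the \emph{left-handed} braid generator, and identify a braid with its
complex:
\[
 \sigma_i=\bigl(e_i\sh{1,0}\to\one\bigr),\qquad
 \sigma_i^{-1}=\bigl(\one\to e_i\sh{-1,0}\bigr).
\]
The braid relations hold up to homotopy, with no shifts. A product of the
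$\sigma_i$ is called a \emph{negative braid}.

Let $H(C)=H_N(C)$ be the homology of $\Hom(\one,C)$. For a braid, this is the
Khovanov homology of the closure, with both gradings negated and shifted. It is
a module over $\End(\one)=\F[X_1,\dots,X_N]/(X_1^2,\dots,X_N^2)$, where $X_i$
is a dot on the $i^{\text{th}}$ strand. Stacking gives an
$\End(\one)$-bilinear product $H(C)\otimes H(C')\to H(CC')$. Let
$s_i\in H(e_i)$ be the saddle, of bidegree $(0,1)$. For any braid $\beta$ there
are exact triangles
\begin{equation}\label{eq:triangles}
 \beta\xrightarrow{\ \iota\ }\beta\sigma_i\longrightarrow\beta e_i\sh{1,0},
 \qquad\qquad
 \beta\sigma_i^{-1}\xrightarrow{\ \iota\ }\beta
   \xrightarrow{\ \cdot s_i\ }\beta e_i\sh{0,-1}.
\end{equation}
More generally, if $\beta'$ is obtained by inserting letters $\sigma_i$ into a
word for $\beta$, we write $\beta\leq\beta'$, and there is an inclusion
$\iota\co\beta\to\beta'$.

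We will use the following standard facts. First, $H(CC')\cong H(C'C)$. Second,
for complexes $C$ and $C'$ on $n$ strands, $\iota$ and multiplication by $s_n$
give isomorphisms
\begin{equation}\label{eq:Markov}
 H_n(CC')\cong H_{n+1}(C\sigma_nC'),\qquad
 H_n(C)\sh{0,1}\cong H_{n+1}(Ce_n).
\end{equation}
Third, for a complex $C$ on $N-2$ strands, let $e_i[C]$ be the result of
inserting $C$ on the through-strands of $e_i$. Then
\begin{equation}\label{eq:circle}
 H_N(e_i[C])\cong H_{N-2}(C)\otimes\F[X]/(X^2)\,\sh{0,1}.
\end{equation}

Define braids $J_k$ and $\tau_k$ on $k$ strands by $J_1=\tau_0=\tau_1=\one$ and
\[
 J_{k+1}=\sigma_kJ_k\sigma_k,\qquad \tau_{k+1}=\tau_kJ_{k+1}.
\]
Then $\tau_k$ is the left-handed full twist, and $J_{k+1}$ commutes with braids
on the first $k$ strands. We abbreviate $\tau_N$ to $\tau$. It commutes with
every crossingless tangle, and
\begin{equation}\label{eq:twist}
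 \tau e_i\simeq e_i[\tau_{N-2}]\sh{2N-2,2}.
\end{equation}
Indeed, two first Reidemeister moves contribute $\sh{2,2}$, and each of the
$2(N-2)$ passages of a strand across the cup contributes $\sh{1,0}$. The same
formula holds for a cup or a cap alone.

\subsection{The stable limit}

A bounded complex has \emph{level at least $a$} if it is homotopy equivalent to
a complex whose summands are $D\sh{b,c}$, with $c\geq a$ and $D$ a crossingless
tangle without circles. It is a \emph{turnback complex} of level at least $a$
if, in addition, every such $D$ differs from $\one$. Both conditions are closed
under extensions.

\begin{lemma}\label{lem:level}
Let $C$ be a turnback complex of level at least $a$.
\begin{enumerate}
\item The product of $C$ with a negative braid, on either side, is a turnback
complex of level at least $a$.
\item The complexes $\tau C$ and $C\tau$ are turnback complexes of level at
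least $a+2$.
\item $H(C)$ is supported in $v\geq a+1$.
\end{enumerate}
The cone of an inclusion between negative braids is a turnback complex of level
at least $0$.
\end{lemma}

\begin{proof}
It suffices to treat a single tangle $D$. If $e_iD$ contains a circle, then
$\sigma_iD\simeq D\sh{1,1}$. Otherwise $\sigma_iD=(e_iD\sh{1,0}\to D)$. This
proves (1), and shows that negative braids also preserve the level of tangles
with unequal numbers of endpoints. Since $D$ factors through a cup, (2) follows
from Equation~\eqref{eq:twist}. The closure of $D$ has at most $N-1$ circles,
which gives (3). Finally, the cone of an inclusion is an iterated extension of
complexes $\gamma e_i\gamma'\sh{1,0}$ with $\gamma$ and $\gamma'$ negative.
\end{proof}

Let $P_N$ be the homotopy colimit of $\one\to\tau\to\tau^2\to\cdots$. This is
the categorified Jones--Wenzl projector \cite{CK,Rozansky}. It satisfies
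$P_Ne_i\simeq0\simeq e_iP_N$, and
\[
 A_N:=H(P_N)=\colim_mH(\tau^m)\cong H_*(\End(P_N))
\]
is a commutative algebra; see \cite{Hogancamp}. For a negative braid $\beta$,
the inclusion $P_N\to P_N\beta$ is an equivalence. We therefore obtain maps
$\rho\co H(\beta)\to A_N$, compatible with inclusions and products. Similarly,
there are algebra maps $A_n\to A_N$ for $n\leq N$.

\begin{lemma}\label{lem:stable}
Let $\gamma$ be a negative braid.
\begin{enumerate}
\item $H(\gamma)$ vanishes for $v<0$, and $H(\gamma)^0$ is spanned by the
inclusion $\psi\co\one\to\gamma$.
\item The map $\rho\co H(\tau^m\gamma)\to A_N$ is an isomorphism for
$v\leq2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:level}, the cone of $\one\to\gamma$ has homology in
$v\geq1$. For $\gamma\leq\gamma'$, the cone of
$\tau^m\gamma\to\tau^m\gamma'$ has homology in $v\geq2m+1$. Now use the long
exact sequences, recalling that connecting maps raise $v$.
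\end{proof}

In particular, $\iota$ is the only non-zero map $\beta\to\beta\gamma$ of
bidegree $(0,0)$, up to homotopy.

\subsection{The link-splitting deformation}

\begin{lemma}\label{lem:BS}
For each negative pure braid $\beta$ on $N$ strands, there is a spectral
sequence with first page $H(\beta)\otimes\overline\F$, whose differentials
raise $v$ by one. These spectral sequences are compatible with products. The
last page has dimension $\binom Nj$ in degree $v=2j$. If $z\in H(\beta)^2$ is a
homogeneous permanent cycle, then $z^2$ vanishes on the last page for
$\beta^2$.
\end{lemma}

\begin{proof}
This is the spectral sequence of \cite{BS}, for distinct weights
$w_1,\dots,w_N\in\overline\F$. At each crossing between strands $i$ and $j$, one
adds to the differential $w_i+w_j$ times the saddle in the reverse direction.
The new terms have bidegree $(1,1)$, so the deformed complex is graded by $v$
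and filtered by $q$. The stacking product is still an $\End(\one)$-bilinear
chain map.

Since $w_i+w_j$ is invertible, rescaling one resolution identifies the deformed
complexes before and after a crossing change, preserving $v$. The deformed
complex is also invariant under Reidemeister moves \cite{BS}. These
identifications are local, so they commute with the $X_i$. Crossing changes
turn $\beta$ into the trivial braid. Hence the total homology is a free module
over $\End(\one)\otimes\overline\F$ on one generator $u$, of degree $v=0$. This
gives the dimensions. A lift of $z$ has the form $\ell u$, with $\ell$ linear in
the $X_i$, and its square is $\ell^2u^2=0$.
\end{proof}

\section{Skein sequences}\label{sec:skein}

Throughout Sections~\ref{sec:skein} and~\ref{sec:algebra}, we set $n=N-1$.

\subsection{Adding a strand}\label{sec:strand}

For a complex $Z$ on $N$ strands, let $M(Z)=H_N(P_nZ)$. This is an
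$A_n$-module. By Lemma~\ref{lem:stable}, the $A_n$-linear map
$M(\tau^j)\to A_N$ is an isomorphism for $v\leq2j$, so
$A_N=\colim_jM(\tau^j)$.

The projector $P_n$ absorbs braids on the first $n$ strands. Hence
Equations~\eqref{eq:Markov} and~\eqref{eq:twist} give
\[
 M(\sigma_n)\cong A_n,\qquad M(\tau^je_n)\cong A_n\sh{2nj,2j+1}.
\]
Moreover, the inclusion
$\tau^j\sigma_n\to\tau^j\tau_n\sigma_nJ_n=\tau^{j+1}\sigma_n^{-1}$ induces an
isomorphism on $M$. Here $\tau_n$ is absorbed after commuting it past $\tau^j$,
and $J_n$ is absorbed after moving it around the closure. The
triangles~\eqref{eq:triangles} now give long exact sequences of $A_n$-modules
\begin{gather}
 \cdots\to M(\tau^j)\to M(\tau^j\sigma_n)\to A_n\sh{2nj+1,\,2j+1}\to\cdots,
 \label{eq:I}\\
 \cdots\to M(\tau^j\sigma_n)\to M(\tau^{j+1})\xrightarrow{\ \cdot s_n\ }
 A_n\sh{2n(j+1),\,2j+2}\to\cdots.\label{eq:II}
\end{gather}

\begin{lemma}\label{lem:x}
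We have $A_N^1=0$, and $A_N^2$ has a basis $x_0,\dots,x_n$, where $x_k$ has
bidegree $(2k,2)$ and comes from $A_{k+1}$. Regard $x_n$ as a class in
$H(\tau)$, using Lemma~\ref{lem:stable}. Then, for each $i$, the map
\[
 x_n\otimes e_i\co e_i\longrightarrow\tau e_i\simeq e_i[\tau_{n-1}]\sh{2n,2}
\]
is, up to the shift, the map induced by $\iota\co\one\to\tau_{n-1}$.
\end{lemma}

\begin{proof}
We use induction, starting from $A_1=\F[x_0]/(x_0^2)$. In degrees $v\leq2$ we
have $A_N=M(\tau)=H(\tau)$. By Sequence~\eqref{eq:II} with $j=0$, this group is
obtained from $A_n$ by adding at most one class, of bidegree $(2n,2)$. By
Lemma~\ref{lem:BS}, $\dim H(\tau)^2\geq N$. So the extra class $x_n$ exists,
and $x_ns_n\neq0$.

The group $H(\tau e_n\sh{0,-1})$ is supported in $v\geq2$. The second triangle
in~\eqref{eq:triangles} therefore shows that $H(\tau\sigma_n^{-1})$ vanishes in
bidegree $(2n,2)$. The braids $\tau\sigma_i^{-1}$ are all conjugate, so the
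same is true for every $i$. Thus $x_ns_i\neq0$, and hence
$x_n\otimes e_i\neq0$. Finally, the maps $e_i\to e_i[\tau_{n-1}]$ of bidegree
$(0,0)$ are identified with $H(\tau_{n-1})^0$, which is spanned by $\iota$.
\end{proof}

Inserting $x_n$ between $P_n$ and $Z$ gives a map $M(Z)\to M(\tau Z)$, natural
in $Z$. It carries Sequences~\eqref{eq:I} and~\eqref{eq:II} for $j$ to the same
sequences for $j+1$. By Lemma~\ref{lem:x}, it is an isomorphism on their third
terms. This has two consequences.
\begin{enumerate}
\item[(S1)] Sequence~\eqref{eq:II} splits, since $x_n^{j+1}$ maps to the
generator of its third term. In particular, $M(\tau)=A_n\oplus A_nx_n$.
\item[(S2)] There is an element $f\in M(\tau)$, of bidegree $(2n,4)$, such that
for every $j\geq1$ the connecting map of Sequence~\eqref{eq:I} sends the
generator to $x_n^{j-1}f$.
\end{enumerate}
Since $A_n^1=0$, it follows that
\begin{equation}\label{eq:quadratic}
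 A_N^4=\bigl(A_n^4\oplus A_n^2x_n\oplus\F x_n^2\bigr)\big/\F f.
\end{equation}
By induction, $A_N^4$ is spanned by the products $x_ax_b$.

\subsection{Adding a full twist}

\begin{lemma}\label{lem:cone}
Let $N\geq3$, and let $Q$ be $H$ of the cone of $\iota\co\tau\to\tau^2$.
\begin{enumerate}
\item $\dim Q^3\leq n$.
\item In each bidegree $(h,4)$, the subspace $\rho(H(\tau))$ has codimension at
most one in $A_N$.
\item For $1\leq j\leq n$, the class $x_nx_j$ does not lie in $\rho(H(\tau))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Factor $\iota$ into the inclusions
\[
 \tau\tau_k\longrightarrow\tau\tau_k\sigma_k\longrightarrow
 \tau\tau_k\sigma_kJ_k\longrightarrow\tau\tau_{k+1},\qquad 1\leq k\leq n.
\]
We determine the homology of their cones in degrees $v\leq4$.

The first cone is $\tau_k\,e_k[\tau_{n-1}]\sh{2n+1,2}$. We claim that, in
degrees $v\leq2$, the group $H(\tau_k\,e_k[\tau_{n-1}])$ is one-dimensional and
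lies in bidegree $(0,1)$. For $k=1$, this follows from
Equation~\eqref{eq:circle} and Lemmas~\ref{lem:stable} and~\ref{lem:x}. For
$k\geq2$, resolve the last crossing of $\tau_k$, using the triangle
\[
 \tau_{k-1}\sigma_{k-1}J_{k-1}\longrightarrow\tau_k\longrightarrow
 \tau_{k-2}e_{k-1}\sh{2k-2,1}.
\]
In the first term, $e_k$ closes the $k^{\text{th}}$ strand into a kink. Removing
the kink gives $H_{n-1}(\tau_{k-1}J_{k-1}\tau_{n-1})\sh{0,1}$, which has the
claimed form by the same two lemmas. The third term gives
$H_{n-1}(\tau_{k-2}\tau_{n-1})\sh{2k-2,3}$, which lies in $v\geq3$. This proves
the claim. So the first cone contributes one class, of bidegree $(2n+1,3)$.

The second cone is $\tau\tau_k\sigma_kC$, where $C=\Cone(\one\to J_k)$ is a
turnback complex on $k$ strands of level at least $0$. Its homology is
$H(\tau\sigma_kC\tau_k)$. Apply Lemma~\ref{lem:level}(2), first on $k$ strands
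and then on $N$ strands. This shows that the homology lies in $v\geq5$.

The third cone is
\[
 \tau\tau_{k+1}e_k\sh{0,-1}\simeq e_k[\tau_{k-1}\tau_{n-1}]\sh{2n+2k,3}.
\]
It contributes one class, of bidegree $(2n+2k,4)$.

This proves (1). It also shows that $Q$ has dimension at most one in each
bidegree $(h,4)$. Since $H(\tau^2)^4=A_N^4$, we obtain (2).

For (3), regard $x_nx_j$ as a class in $H(\tau\tau_{j+1})$. Applying
Lemma~\ref{lem:x} to both factors shows that $x_nx_js_j\neq0$. In other words,
$x_nx_j$ has non-zero image in the third cone for $k=j$. So it is non-zero in
the homology of $\Cone(\tau\to\tau\tau_{j+1})$. None of the later cones has a
class of bidegree $(2n+2j+1,3)$, so it remains non-zero in $Q$.
\end{proof}

\section{The stable algebra}\label{sec:algebra}

It remains to identify the element $f$ of (S2).

\begin{lemma}\label{lem:f}
If $n$ is odd then $f=0$. If $n$ is even then $f=x_{n/2}^2$.
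\end{lemma}

\begin{proof}
Consider the spectral sequences of Lemma~\ref{lem:BS}. For $\tau$, the first
and last pages both have dimension $N$ in degree $v=2$, so the $x_a$ are
permanent cycles. Their products span $H(\tau^2)^4=A_N^4$, and therefore span
the last page for $\tau^2$ in degree $v=4$. That space has dimension
$\binom N2$, and the squares $x_a^2$ vanish in it. So the products $x_ax_b$
with $a<b$ form a basis of it. Consequently, every quadratic form in the $x_a$
which vanishes in $A_N$ is a sum of squares. Since $f$ is given by such a form
and has $h=2n$, it is zero if $n$ is odd, and it is $0$ or $x_{n/2}^2$ if $n$
is even.

Suppose that $n$ is even and $f=0$. By (S1) and (S2), $A_N$ then has a class of
bidegree $(2n+1,3)$ which does not come from $M(\tau)$. This class lies in
$H(\tau^2)$ and does not come from $H(\tau)$. So the connecting map
$Q^3\to H(\tau)^4$ is not injective. By Lemma~\ref{lem:cone}(1), the kernel of
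$\iota\co H(\tau)^4\to H(\tau^2)^4$ has dimension less than $n$.

On the other hand, let $\ell=\sum a_kX_k$ with $\sum a_k=0$. The class
$X_k+X_{k+1}$ dies in $H(\sigma_k)$, so $\ell\psi=0$ in $H(\tau)$. Hence
$\iota(\ell x_n)=x_n\cdot\ell\psi=0$. By Lemma~\ref{lem:x}, the class
$\ell x_ns_i$ corresponds under Equation~\eqref{eq:circle} to
\[
 (a_i+a_{i+1})X+\Bigl(\sum_{k\neq i,i+1}a_k\Bigr)x_0=(a_i+a_{i+1})(X+x_0).
\]
So if $\ell x_n=0$, then all the $a_k$ are equal. Since $N$ is odd and their
sum is zero, they all vanish. Thus the classes $\ell x_n$ form an
$n$-dimensional subspace of the kernel, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
We use induction on $N$. If $n$ is odd, then $f=0$, and Sequences~\eqref{eq:I}
and~\eqref{eq:II} split for $j\geq1$. Let $\xi_n\in M(\tau\sigma_n)$ lift the
generator in Sequence~\eqref{eq:I} for $j=1$. Then $x_n^{j-1}\xi_n$ lifts the
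generator for each $j\geq1$. So $A_N$ is free over $A_n[x_n]$ on $1$ and
$\xi_n$.

If $n$ is even, then $f=x_{n/2}^2$ is not a zero divisor in $A_n$, by the
inductive hypothesis. Induction on $j$ shows that the connecting maps in (S2)
are injective, and that $M(\tau^j)$ is the quotient of
$\bigoplus_{i\leq j}A_nx_n^i$ by the submodule generated by the $fx_n^i$ with
$i\leq j-2$. So $A_N=A_n[x_n]/(x_{n/2}^2)$.
\end{proof}

We will also need one class which comes from a single full twist.

\begin{proposition}\label{prop:binomial}
If $n\geq4$, then $x_nx_{n-2}+x_{n-1}^2$ lies in $\rho(H(\tau))$.
\end{proposition}

\begin{proof}
In bidegree $(4n-4,4)$, the algebra $A_N$ has basis $x_nx_{n-2}$ and
$x_{n-1}^2$. By Lemma~\ref{lem:cone}, the image of $H(\tau)$ in this bidegree
is non-zero and does not contain $x_nx_{n-2}$. So it suffices to rule out a
class $z\in H(\tau)$ with $\rho(z)=x_{n-1}^2$.

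Suppose that $z$ exists. By Equation~\eqref{eq:quadratic},
$M(\tau)=A_n\oplus A_nx_n$ injects into $A_N$ in this bidegree. So the image of
$z$ in $M(\tau)$ lies in $A_n$, and $zs_n$ vanishes in $M(\tau e_n)$. In the
relevant bidegree, $H(\tau e_n)$ is spanned by the class corresponding to
$x_{n-2}\in H(\tau_{n-1})$, which is non-zero in $M(\tau e_n)$. Hence $zs_n=0$.
By~\eqref{eq:triangles} and~\eqref{eq:Markov}, $z$ comes from a class
\[
 z'\in H_n(\tau_nJ_n)\cong H_N(\tau_n\sigma_nJ_n)=H_N(\tau\sigma_n^{-1}),
\]
and $\rho(z')=x_{n-1}^2$ in $A_n$.

Now $\tau_n^2=\tau_nJ_n\tau_{n-1}$, and $\tau_{n-1}$ ends with the letter
$\sigma_{n-2}$. So the inclusion $\tau_nJ_n\to\tau_n^2$ factors through
$\tau_n^2\sigma_{n-2}^{-1}$, and the image of $z'$ in $H_n(\tau_n^2)$ is killed
by $s_{n-2}$. By Lemma~\ref{lem:stable}, this image is $x_{n-1}\cdot x_{n-1}$.
But $x_{n-1}x_{n-1}s_{n-2}\neq0$, by Lemma~\ref{lem:x}.
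\end{proof}

\section{Differentials}\label{sec:differentials}

\subsection{Khovanov--Floer theories}

\begin{definition}\label{def:KF}
A \emph{bigraded Khovanov--Floer theory} assigns to each oriented link $L$ a
spectral sequence $(E_r(L),d_r)_{r\geq2}$, with $E_2(L)=\Kh(L;\F)$, so that:
\begin{enumerate}
\item the map on $\Kh$ induced by an oriented link cobordism is a morphism of
spectral sequences;
\item the isomorphism $\Kh(L)\otimes\Kh(L')\cong\Kh(L\sqcup L')$ is an
isomorphism of spectral sequences;
\item the spectral sequence of an unlink collapses at $E_2$; and
\item each page inherits the usual bigrading of $\Kh(L)$, and $d_r$ raises the
homological grading by $r$ and the quantum grading by $2r-2$.
\end{enumerate}
\end{definition}

Conditions (1)--(3) hold for every Khovanov--Floer theory in the sense of
\cite{BHL}: the first is \cite[Theorem 1.5]{BHL}, and the others are among the
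axioms there. The perfect pairing between the Khovanov homologies of a link and
of its mirror is induced by a cobordism. So $\dim E_\infty$ is unchanged by
mirroring, and we may work with left-handed torus links.

In our gradings, $d_r$ has bidegree $(-r,2-r)$. In particular it lowers
\[
 \delta=(h-v)/2
\]
by one. The product $H(\beta)\otimes H(\beta')\to H(\beta\beta')$ is induced by
$N$ oriented saddles. Each inclusion $\beta\to\beta\sigma_i$ is induced by a
half-twisted band, and adding a strand is induced by a birth. It follows that
\[
 E_r[N]:=\colim_mE_r(\tau_N^m)
\]
is a spectral sequence of commutative algebras with $E_2[N]=A_N$, whose
differentials are derivations. The maps $\rho$ and $A_n\to A_N$ are morphisms
of spectral sequences.

For the rest of this section, fix a normalized theory. We write $\Lambda[G]$
for the commutative algebra on a set $G$ of generators, subject only to the
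relations that their squares vanish.

\subsection{Three strands}

\begin{lemma}\label{lem:three}
In the spectral sequence $E_r[3]$, the classes $x_0$, $x_1$ and $\xi_1$ are
permanent cycles, and $d_2x_2=x_1$. Either $x_1x_2$ is a permanent cycle, or
$d_3(x_1x_2)=\xi_1$ and $x_1x_2\xi_1$ is a permanent cycle.
\end{lemma}

\begin{proof}
The group $H_2(\sigma_1^3)$ is six-dimensional, so the spectral sequence of the
trefoil collapses. This group contains $x_0$, $x_1$ and $\xi_1$, which are
therefore permanent cycles. For degree reasons, $\xi_1^2\in A_2$ is a multiple
of $x_1^3$, so it vanishes in $A_3$.

Let $B\subset A_3$ be the span of the $16$ square-free monomials in $x_0$,
$x_1$, $x_2$ and $\xi_1$. Thus $A_3=\F[x_2^2]\otimes B$. The knot $T(3,7)$ is
the closure of $\beta=\tau^2\sigma_1\sigma_2$. We have $\tau^2\leq\beta$ and
$\tau\sigma_1^5\leq\beta$. Taking products, we see that $\rho(H(\beta))$
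contains
\begin{equation}\label{eq:T37}
 B\oplus\F x_2^2\oplus\F x_0x_2^2.
\end{equation}
Since $\dim H(\beta)=18$ (see \cite[Appendix A]{Seed}, where the reduced
homology is listed), $\rho$ identifies $H(\beta)$ with this subspace.

Suppose that $d_2x_2=0$. The only other possible differential on $x_2$ is
$d_4x_2=1$. If it occurs, then $B$ is acyclic for $d_4$, so
$\dim E_\infty(T(3,7))\leq2$. If it does not, then $E_r[3]$ collapses. In that
case $1$, $x_0$ and $x_1$, which come from
$\sigma_1^3\leq(\sigma_1\sigma_2)^5$, show that $\dim E_\infty(T(3,5))\geq3$.
Both conclusions contradict the normalization.

So $d_2x_2=x_1$, and $E_3[3]=\F[x_2^2]\otimes\Lambda[x_0,\xi_1,x_1x_2]$. For
degree reasons, $x_2^2$ is a permanent cycle. If $d_3(x_1x_2)=0$, the only
remaining possible differential on a generator is $d_6(x_1x_2)=1$. If
$d_3(x_1x_2)=\xi_1$, it is $d_9(x_1x_2\xi_1)=1$. On the pages before either of
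these, the summands of~\eqref{eq:T37} give direct summands of the complex
$E_r[3]$, so $E_r(\beta)$ continues to inject. Either differential would then
kill all that remains of $B$, again giving $\dim E_\infty(T(3,7))\leq2$.
\end{proof}

\subsection{The first differential}

\begin{proposition}\label{prop:d2}
In $E_2[2g+1]$ we have $d_2x_{2i}=x_{2i-1}$ and $d_2x_{2i-1}=0$ for
$1\leq i\leq g$. Also, $d_2x_0=0$ and $d_2\xi_k=0$.
\end{proposition}

\begin{proof}
The last two equations hold for degree reasons. Similarly,
$d_2x_k=c_kx_{k-1}$ for some $c_k\in\F$, which by naturality does not depend on
the number of strands. Lemma~\ref{lem:three} gives $c_2=1$.

Let $n\geq4$ be even, and suppose that $c_{n-2}=1$. Work on $n+1$ strands. The
subspace $\rho(H(\tau))$ is preserved by $d_2$. By
Proposition~\ref{prop:binomial}, it therefore contains
\[
 d_2\bigl(x_nx_{n-2}+x_{n-1}^2\bigr)=c_nx_{n-1}x_{n-2}+x_nx_{n-3}.
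\]
By Lemma~\ref{lem:cone}(3), it does not contain $x_nx_{n-3}$. So $c_n=1$.
Finally, $d_2^2=0$ gives $c_{2i-1}=0$.
\end{proof}

\subsection{The higher differentials}

Let $N=2g+1$, and put
\[
 y_i=x_{2i}^2\quad(g/2<i\leq g),\qquad
 a_i=x_{2i-1}x_{2i}\quad(1\leq i\leq\lceil g/2\rceil).
\]
Let $R$ be the polynomial ring on the $y_i$; it has $\lceil g/2\rceil$
variables. The relevant degrees are as follows.
\[
\begin{array}{c|cccc}
 & x_0&\xi_k&y_i&a_i\\ \hline
 v&2&3&4&4\\
 \delta&-1&k-1&4i-2&4i-3
\end{array}
\]

\begin{proposition}\label{prop:pages}
For every $r\geq3$ we have $E_r[N]=R\otimes\Lambda[G_r]$. Here $G_r$ consists
of $x_0$, some of the $\xi_k$, and a set of \emph{special} classes, which
satisfy
\[
 \delta\equiv1\pmod 4,\qquad 4\leq v\leq r+3.
\]
For $r=3$, all the $\xi_k$ occur, and the special classes are the $a_i$. The
only non-zero differentials on generators take a special class to some $\xi_k$
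with $k\equiv1\pmod4$. In particular, $R\otimes\Lambda[x_0]$ injects into
every page $E_r[N]$ with $r\geq3$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:algebra} and Proposition~\ref{prop:d2}, the complex
$(A_N,d_2)$ is a tensor product. It has one factor for each pair
$x_{2i-1},x_{2i}$, and factors with zero differential for $x_0$ and the
$\xi_k$. The homology of the $i^{\text{th}}$ factor is $\Lambda[a_i]$ if
$2i\leq g$, it is $\F[y_i]\otimes\Lambda[a_i]$ if $2i-1=g$, and it is $\F[y_i]$
if $2i-1>g$.

To finish the case $r=3$, we check that $\xi_k^2=0$ in $E_3[N]$. This class has
bidegree $(4k+2,6)$ and comes from $A_{k+1}$, so it is a cubic polynomial in
$x_0,\dots,x_k$. The only non-zero class in $E_3[N]$ of this bidegree that can
be represented by a cubic polynomial is $x_0x_kx_{k+1}$. That class is detected
by the coefficient of the monomial $x_0x_kx_{k+1}$, which vanishes on
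boundaries and on $\xi_k^2$.

Now assume the description of $E_r[N]$. In degrees $v\leq5$, this page is
spanned by $1$, the generators, and the products $x_0\xi_k$. Recall that $d_r$
lowers $\delta$ by one and $v$ by $r-2$. We examine the generators in turn.
\begin{itemize}
\item The class $x_0$ is a cycle, since it has $h=0$.
\item The class $d_r\xi_k$ has $v\leq2$ and $\delta=k-2$. It could be non-zero
only for $k=1$, and Lemma~\ref{lem:three} excludes this.
\item The class $d_ry_i$ has $v\leq3$, and its $\delta$-degree is odd and
positive. There is no such non-zero class.
\item If $b$ is special, then $d_rb$ has $v\leq5$ and $\delta\equiv0\pmod4$. So
it is $0$, or $1$, or some $\xi_k$ with $k\equiv1\pmod4$.
\end{itemize}
If $d_rb=1$, then $\delta(b)=1$. By the construction of $G_r$ in the next
paragraph, the only special class with $\delta=1$ is $a_1$ or, once
$d_3a_1=\xi_1$ has occurred, $a_1\xi_1$. Both come from $E_r[3]$, where
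Lemma~\ref{lem:three} excludes this differential. So $d_rb\neq1$.

After a linear change among special classes of equal bidegree, $d_r$ therefore
takes some special classes to distinct classes $\xi_k$, and vanishes on all the
other generators. If $d_rb=\xi_k$, then the homology of $\Lambda[b,\xi_k]$ is
$\Lambda[b\xi_k]$. In this situation $v(b)=r+1$, so
\[
 v(b\xi_k)=r+4,\qquad \delta(b\xi_k)=2\delta(b)-1\equiv1\pmod4.
\]
Replacing each such pair $b,\xi_k$ by $b\xi_k$ gives a set $G_{r+1}$ of the
required form.
\end{proof}

\section{Putting it all together: comparing the spectral sequences}
\label{sec:together}

The double cover of $T(2g+1,(4g+2)k+1)$ is the Brieskorn sphere
$\Sigma(2,2g+1,(4g+2)k+1)$. Up to orientation, this is $-1/k$ surgery on the
right-handed torus knot $T(2,2g+1)$ \cite{Moser}. For $q>0$, the Heegaard Floer
homology $\HFa$ of $p/q$ surgery on that knot has dimension
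$p+2\max(0,(2g-1)q-p)$ \cite[Section 9]{OSrat}. Hence
\begin{equation}\label{eq:HF}
 \dim\HFa\bigl(\Sigma(T(2g+1,(4g+2)k+1))\bigr)=(4g-2)k+1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $N=2g+1$. We first check that $y_i$, regarded as a class in $H(\tau^2)$, is
a permanent cycle. The map $\rho\co H(\tau^2)\to A_N$ is an isomorphism for
$v\leq4$. Since $d_2$ preserves $v$, the same is true on $E_3$, and in
particular $d_2y_i=0$. Any later differential of $y_i$ has $v\leq3$ and odd
positive $\delta$-degree, and $E_3$ vanishes in those degrees.

It follows that the monomials of degree at most $k$ in the $y_i$, and their
products with $x_0$, are permanent cycles in $H(\tau^{2k})$. So they give
permanent cycles for the braid $\tau^{2k}\sigma_1\cdots\sigma_{N-1}$, whose
closure is $T(N,2Nk+1)$. By Proposition~\ref{prop:pages}, their images in
$E_r[N]$ are linearly independent for all $r\geq3$. They are therefore
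independent in $E_\infty(T(N,2Nk+1))$. There are $2\binom{k+d}{d}$ of them,
which proves Inequality~\eqref{eq:bound1}. The sharper
Inequality~\eqref{eq:bound2} is proved in Section~\ref{sec:example}.

A theory with $\dim E_\infty(K)=2\dim\HFa(\Sigma(K))$ for all knots would be
normalized. For $g=3$ and $k$ large, Inequality~\eqref{eq:bound1} would then
contradict Equation~\eqref{eq:HF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Szab\'o's spectral sequence is a Khovanov--Floer theory
\cite[Theorem 1.7]{BHL}, and it is bigraded by construction \cite{Szabo}. For
$T(2,3)$, $T(3,5)$ and $T(3,7)$, the computations in
\cite[Sections 1 and 4]{Seed} show that Equation~\eqref{eq:conj} holds and that
$\dim\Sz=2\dim\rSz$. So the theory is normalized, and
Theorem~\ref{thm:general} applies.

The reduced complex is a subcomplex of the unreduced one. By
\cite[Proposition 1.3]{Seed}, its spectral sequence is isomorphic to that of
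the quotient complex. Hence $\dim\Sz(K)\leq2\dim\rSz(K)$ for every knot. The
first statement now follows from Inequality~\eqref{eq:bound1} and
Equation~\eqref{eq:HF}, and the second follows because $d$ can be arbitrarily
large. Finally, $8k^2-20k+25>2(10k+1)$ for $k\geq5$. For $k=5$, the two sides
are $125$ and $102$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Baldwin}]
Assign to $L$ the spectral sequence of Theorem~\ref{thm:LOT} for the split
union of $L$ and a based unknot. Its $E_2$ page is $\Kh(L)$, and its last page
has dimension $2\dim\HFa(\Sigma(L))$. It satisfies conditions (1)--(3) of
Definition~\ref{def:KF} by \cite[Theorems 1.4 and 1.6]{BHL}; here a disjoint
union of links corresponds to a connected sum along the based unknots. For
$g=3$, the proof of Theorem~\ref{thm:general} uses condition (4) only for torus
links on at most seven strands. So condition (4) must fail for one of them.
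\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
The knot $T(2,7)$ is strongly invertible. By the Montesinos trick
\cite{Montesinos}, its $-1/k$ surgeries are the branched double covers of knots
$K_k$ obtained by inserting $k$ half-twists between two strands of a fixed
diagram. The skein exact sequence gives $\dim\Sz(K_k)\leq\dim\Kh(K_k)=O(k)$.
But $T(7,14k+1)$ has the same branched double cover as $K_k$, and its Szab\'o
homology grows at least quadratically.
\end{proof}

\subsection{An example}\label{sec:example}

We work out the case $N=7$, and prove Inequality~\eqref{eq:bound2}. Here
\[
 E_3[7]=\F[y_2,y_3]\otimes\Lambda[x_0,\xi_1,\xi_3,\xi_5,a_1,a_2].
\]
The only possible values of $d_3$ on generators are $d_3a_1=\xi_1$ and
$d_3a_2=\xi_5$. A later differential on a generator would have to take a new
special class $a_i\xi_{4i-3}$ to $\xi_{8i-7}$. This cannot happen: for $i=1$
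the target has already been killed, and for $i=2$ it does not exist. So the
spectral sequence collapses at $E_4$. Whichever of the two differentials
occur, $E_4[7]$ contains
\begin{equation}\label{eq:survivors}
 \F[y_2,y_3]\otimes\Lambda[x_0,\ \xi_3,\ a_1\xi_1,\ a_2\xi_5].
\end{equation}

Let $\beta=\tau^{2k}\sigma_1\cdots\sigma_6$, whose closure is $T(7,14k+1)$. By
Lemma~\ref{lem:stable}, $\rho$ is an isomorphism on $E_2$ for $v\leq4k$. The
same holds on $E_3$, since $d_2$ preserves $v$. Since $d_3$ lowers $v$ by one,
$\rho$ is surjective on $E_4$ for $v\leq4k$ and injective for $v\leq4k-1$.

For $r\geq4$, a differential leaving the range $v\leq4k$ of $E_r(\beta)$ lands
in the range $v\leq4k-2$. If $\rho$ is injective there, this differential
vanishes, because $E_r[7]$ has collapsed. The injectivity for $v\leq4k-1$ then
passes to the next page, which in this range is a quotient through which $\rho$
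factors. By induction, $E_\infty(\beta)$ surjects onto $E_4[7]$ in degrees
$v\leq4k$.

It remains to count the monomials of~\eqref{eq:survivors} with $v\leq4k$. The
two polynomial generators have $v=4$, and the four exterior generators have
$v=2,3,7,7$. Among the $16$ exterior monomials, $\lceil v/4\rceil$ takes the
values $0,1,2,3,4,5$ with multiplicities $1,2,3,6,2,2$. For $k\geq3$, the count
is therefore
\[
 \binom{k+2}2+2\binom{k+1}2+3\binom k2+6\binom{k-1}2
 +2\binom{k-2}2+2\binom{k-3}2=8k^2-20k+25.
\]
This proves Inequality~\eqref{eq:bound2}. In particular,
\[
 \dim\Sz(T(7,71))\geq125>102=2\dim\HFa(\Sigma(2,7,71)).
\]

\end{document}
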